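# Oriented graphs of maximum degree Δ have dichromatic number O(Δ/log Δ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 1979 conjecture of Erdős and Neumann-Lara that every oriented graph of maximum degree $\Delta$ can be partitioned into $O(\Delta/\log\Delta)$ acyclic sets. The previous bounds were linear in $\Delta$. We also prove that every digraph with maximum out-degree $\Delta$ and biclique number $\omega$ has dichromatic number $O(\Delta\log(\omega\log\Delta)/\log\Delta)$. This second bound is new even for undirected graphs, and it is tight for $\omega\ge\log^2\Delta$.

## 1. Introduction

Digraphs are finite, with no loops or parallel arcs. A *digon* is a pair of opposite arcs, and an *oriented graph* is a digraph with no digon. A *biclique* is a set of vertices pairwise joined by digons. Edges, degrees, distances and neighborhoods $N(v)$ refer to the underlying simple graph, and $e(I)$ is the number of edges inside $I$.

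A vertex set is *acyclic* if it induces no directed cycle. We write $\mathrm{ac}(D)$ for the number of acyclic sets of $D$ and $\vec\alpha(D)$ for their maximum size. A *dicoloring* is a coloring with acyclic classes, and the *dichromatic number* $\vec\chi(D)$ is the least number of colors in one. Put
$$\tilde\Delta=\max_v\sqrt{d^+(v)d^-(v)},\qquad \Delta^+=\max_v d^+(v),\qquad \Delta_{\min}=\max_v\min\{d^+(v),d^-(v)\}.$$
Thus $\Delta_{\min}\le\min\{\tilde\Delta,\Delta^+\}$. Logarithms are natural and all implied constants are absolute.

### Previous results

Erdős and Neumann-Lara [8] conjectured that oriented graphs of maximum degree $\Delta$ satisfy $\vec\chi=O(\Delta/\log\Delta)$; see [14]. McDiarmid and Mohar made the same conjecture for $\tilde\Delta$; see [11]. After work of Harutyunyan and Mohar, Golowich, and Steiner, the best bounds were $\vec\chi\le\Delta/3+2$ and $\vec\chi\le\tilde\Delta/\sqrt2+2$, both due to Kawarabayashi and Picasarri-Arrieta [13].

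In terms of out-degree, the best bound was $\Delta^+-1$ for large $\Delta^+$ [9]. The paper [14] lists the bounds $\Delta^+-2$ and $(1-\varepsilon)\Delta^+$ as open problems.

Aharoni, Berger and Kfir [1] conjectured a sharp lower bound of order $n\log d/d$ on $\vec\alpha$ for oriented graphs with $n$ vertices and average degree $d$. This order was known for random oriented graphs; see [10]. To my knowledge, only order $n/d$ was known in general.

For undirected graphs with clique number $\omega$, Bonamy, Kelly, Nelson and Postle [5] proved $\chi=O(\Delta\sqrt{\log\omega/\log\Delta})$, extending an independence bound from [3]. OpenAI [16] recently proved $\chi=O_\omega(\Delta/\log\Delta)$. The dependence on $\omega$ has been made linear by Kang for the independence number (see [7]), and by Davies, Dhawan, Methuku, Nguyen and Seo [7] for fractional coloring.

### New results

**Theorem 1.** Every oriented graph of maximum degree $\Delta\ge2$ satisfies $\vec\chi=O(\Delta/\log\Delta)$.

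**Theorem 2.** Every oriented graph with $n$ vertices and average degree at most $d$ satisfies $\vec\alpha\ge(\frac1{40}-o(1))\,n\log d/d$ as $d\to\infty$.

Random tournaments show that both results are tight up to a constant factor.

**Theorem 3.** Let $\Delta\ge3$. Every digraph with $\Delta_{\min}\le\Delta$ and no biclique of size greater than $\omega$ satisfies
$$\vec\chi=O\Big(\Delta\,\frac{\log\omega+\log\log\Delta}{\log\Delta}\Big).$$

With $\omega=1$, Theorem 3 solves both out-degree problems of [14]. It also proves the conjecture $\vec\chi\le\lceil\tilde\Delta/2\rceil+1$ of [11] for large $\tilde\Delta$.

For undirected graphs, viewed as symmetric digraphs, Theorem 3 improves the earlier bounds whenever $\log\log\Delta\ll\omega\le\Delta^{o(1)}$. It is tight for $\log^2\Delta\le\omega\le\Delta$, as the random graph $G(\Delta+1,\,1-\omega^{-1/3})$ shows.

We do not quite reach the McDiarmid–Mohar conjecture. Let $t=\sqrt{\log\log\tilde\Delta}$. Apply Theorem 3 to the vertices with $\min\{d^+,d^-\}\le\tilde\Delta/t$, and Theorem 1 to the others, which have degree at most $2t\tilde\Delta$. This gives $\vec\chi=O(t\tilde\Delta/\log\tilde\Delta)$ for oriented graphs, a factor $t$ above the conjectured bound.

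Both coloring theorems rest on a general principle. Call a class $\mathcal C$ of digraphs *closed* if it contains every digraph that has a homomorphism (an arc-preserving map) to a member of $\mathcal C$. The digraphs with no biclique larger than $\omega$ form a closed class. In particular, so do the oriented graphs.

**Theorem 4.** Let $\mathcal C$ be closed, let $\Delta$ exceed a suitable absolute constant, and let $1\le k\le\log\Delta$. Suppose that for every $d\in[\Delta^{1/16},\Delta]$, every $H\in\mathcal C$ of maximum degree at most $d$ has $\vec\alpha(H)\ge k|V(H)|/d$. Then every $D\in\mathcal C$ of maximum degree at most $\Delta$ has $\vec\chi(D)=O(\Delta/k)$.

Theorem 1 follows from Theorems 2 and 4 with $k=(\log\Delta)/700$, using the greedy bound $\Delta+1$ when $\Delta$ is bounded. We prove Theorem 2 in Section 2 and Theorem 4 in Section 3. Section 4 proves Theorem 3.

We use two standard facts. For a random set $I$ with Shannon entropy $\operatorname{Ent}(I)$, and any function $F$,
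$$\log\sum_A e^{F(A)}\ge\operatorname{Ent}(I)+\mathbb E F(I),\tag{1}$$
where the sum is over any family containing the possible values of $I$. Also, every $n$-vertex digraph satisfies
$$\log\mathrm{ac}(D)\le\vec\alpha\log(en/\vec\alpha).\tag{2}$$

## 2. Large acyclic sets

We give integer labels to some vertices and penalize arcs along which the label fails to increase. Splitting each label in two makes a quarter of the tied arcs increasing, and this gain pays for a higher penalty on ties. A variance identity shows that the decreasing arcs created by the split can then be forbidden at almost no cost. Iterating sends the penalty to infinity.

### 2.1 A variance identity

Let $\Omega$ be a finite set of *sites* with activities $\lambda_x\in[0,1]$. Let $\kappa:\Omega^2\to[0,1]$ be symmetric, with $\kappa(x,x)=0$. The associated *pair model* is the random set $X\subseteq\Omega$ with probabilities proportional to
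$$\prod_{x\in X}\lambda_x\prod_{\{x,y\}\in\binom X2}\kappa(x,y).$$
Put $a_x=\lambda_x\prod_{y\in X}\kappa(x,y)\in[0,1]$. This is zero if $x\in X$. Otherwise it is the factor by which adding $x$ changes the probability. Hence $\mathbb E[\mathbf 1_{x\in X}\,g(X)]=\mathbb E[a_x\,g(X\cup\{x\})]$ for every function $g$. In particular,
$$\mathbb P(x\in X)=\mathbb Ea_x,\qquad \mathbb P(x,y\in X)=\kappa(x,y)\,\mathbb Ea_xa_y\quad(x\ne y),\tag{3}$$
and $\mathbb E[\mathbf 1_{x\in X}a_y]=\kappa(x,y)\,\mathbb Ea_xa_y$ for all $x,y$. Expanding the square gives, for every $f:\Omega\to\mathbb R$,
$$0\le\mathbb E\Big(\sum_x f_x(\mathbf 1_{x\in X}-a_x)\Big)^2=\sum_xf_x^2\,\mathbb Ea_x+\sum_{x,y}f_xf_y\,(1-\kappa(x,y))\,\mathbb Ea_xa_y.\tag{4}$$
This is a discrete form of the variance formula for innovations of Gibbs point processes [2]; see also [6].

### 2.2 Labelings

Let $D$ be an oriented graph on a set $V$ of $n$ vertices. A *configuration* is a set $X\subseteq V\times[m]$ that uses each vertex at most once, that is, a partial labeling of $V$. An arc from a vertex labeled $i$ to a vertex labeled $j$ is *tied* if $i=j$ and *backward* if $i>j$. Let $T(X)$ and $B(X)$ count these arcs, and set
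$$Z(m,\lambda,\gamma,\beta)=\sum_X(\lambda/m)^{|X|}e^{-\gamma T(X)-\beta B(X)}.$$
When $\beta=\infty$, the sum is restricted to configurations with $B(X)=0$. For $\lambda\le1$ and $\gamma,\beta\ge0$, the summands define a pair model.

**Lemma 5.** If $0<\lambda\le1$, $\gamma\ge0$ and $1\le\beta<\infty$, then
$$\mathbb EB\le2m\,e^{\gamma-\beta}\,\mathbb E(|X|+T).$$

*Proof.* For labels $i<j$, let $f$ be $1$ on sites labeled $i$, be $-1$ on sites labeled $j$, and be $0$ elsewhere. Sum (4) over all $i<j$. The resulting sum of the products $f_xf_y$ is $m-1$ if $x$ and $y$ have the same label, and $-1$ otherwise.

The first sum in (4) contributes $(m-1)\mathbb E|X|$. By (3), the contributions to the second sum are as follows.

- Pairs with $x=y$ give at most $(m-1)\mathbb E|X|$, since $a_x^2\le a_x$.
- Distinct sites at the same vertex give a nonpositive amount.
- Tied arcs give $2(m-1)(e^\gamma-1)\mathbb ET$.
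- Backward arcs give $-2(e^\beta-1)\mathbb EB$.

All other pairs have $\kappa=1$. Hence $(e^\beta-1)\mathbb EB\le me^\gamma\,\mathbb E(|X|+T)$. Finally, $e^\beta-1\ge e^\beta/2$. ∎

**Lemma 6.** Let $\lambda>0$ and $\gamma\ge0$.

(a) $Z(2m,\lambda,\frac54\gamma,\frac32\gamma)\ge Z(m,\lambda,\gamma,\infty)$.

(b) Let $\beta\ge1$ and $\delta=2me^{\gamma-\beta}$. If $\delta\le\gamma$ and $\lambda e^\delta\le1$, then $Z(m,\lambda e^\delta,\gamma-\delta,\infty)\ge Z(m,\lambda,\gamma,\beta)$.

*Proof.* (a) Take a configuration $X$ with labels in $[m]$ and no backward arc. Independently at each labeled vertex, replace its label $i$ by $2i-1$ or $2i$, uniformly at random. A tied arc stays tied with probability $1/2$ and becomes backward with probability $1/4$. No other arc becomes tied or backward. The expected new penalty is therefore
$$\big(\tfrac12\cdot\tfrac54+\tfrac14\cdot\tfrac32\big)\gamma T(X)=\gamma T(X).$$
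By Jensen's inequality, the $2^{|X|}$ refinements of $X$ have total weight at least $(\lambda/m)^{|X|}e^{-\gamma T(X)}$. Sum over $X$.

(b) For $t\ge0$ put $\eta(t)=\delta(1-e^{-t})$. By Lemma 5,
$$\frac{d}{dt}\log Z\big(m,\lambda e^{\eta(t)},\gamma-\eta(t),\beta+t\big)=\delta e^{-t}\,\mathbb E(|X|+T)-\mathbb EB\ge0.$$
Let $t\to\infty$. ∎

**Proposition 7.** Every oriented graph satisfies
$$\mathrm{ac}(D)\ge\sum_{I\subseteq V}2^{-|I|}e^{-20e(I)}.$$

*Proof.* Put $\gamma_j=20(6/5)^j$ and $\delta_j=2^{j+2}e^{-\gamma_j/4}$. Since $\gamma_j/4\ge5+j$,
$$\sum_{j\ge0}\delta_j\le\frac{4e^{-5}}{1-2/e}<0.11.$$
Define $\lambda_0=1/2$ and $\lambda_{j+1}=\lambda_je^{\delta_j}$. Then $\lambda_j\le1$ and $\frac54\gamma_j-\delta_j\ge\gamma_{j+1}$ for all $j$. Applying Lemma 6(a) and then Lemma 6(b) gives
$$Z(2^{j+1},\lambda_{j+1},\gamma_{j+1},\infty)\ge Z(2^j,\lambda_j,\gamma_j,\infty).$$
For $j=0$, the right side is the sum in the proposition.

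The labelings of a given set $I$ contribute at most $1$ to $Z(2^j,\lambda_j,\gamma_j,\infty)$. If $I$ contains a directed cycle, they contribute at most $e^{-\gamma_j}$, because the label cannot increase along every arc of the cycle. Thus $Z(2^j,\lambda_j,\gamma_j,\infty)\le\mathrm{ac}(D)+2^ne^{-\gamma_j}$. Let $j\to\infty$. ∎

*Proof of Theorem 2.* Let $I$ contain each vertex independently with probability $p=\log d/(20d)$. Proposition 7 and (1) give
$$\log\mathrm{ac}(D)\ge np\Big(\log\frac1{2p}-10pd\Big)=\Big(\frac1{40}-o(1)\Big)\frac{n\log^2d}{d}.$$
The theorem follows from (2). ∎

## 3. From acyclic sets to colorings

Throughout this section we assume the hypotheses of Theorem 4. We first obtain random dicolorings that miss each vertex with small probability. These may have long-range dependence, so the local lemma does not apply to them. Instead, we split the digraph into similar parts and color the parts one at a time. Perron vectors are used to keep the union of the uncolored sets sparse.

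### 3.1 Coloring almost every vertex

**Lemma 8.** Let $H\in\mathcal C$ have maximum degree at most $d$, where $4d\in[\Delta^{1/16},\Delta]$. Then $H$ has a random acyclic set containing each vertex with probability at least $k/(16d)$.

*Proof.* By the minimax theorem, it suffices to find, for any positive vertex weights, an acyclic set with a fraction $k/(16d)$ of the total weight. After scaling and rounding, at the cost of a factor $2$, we may assume that all weights $w_v$ lie in $\{1,2,4,\dots\}$.

Define $H'$ as follows. Its vertices are the pairs $(v,L)$, where $L\subseteq[0,1)$ is a half-open dyadic interval of length $1/w_v$. There is an arc from $(u,L)$ to $(v,L')$ if $uv$ is an arc of $H$ and $L\cap L'\ne\emptyset$. Then $H'\in\mathcal C$. It has $n'=\sum_vw_v$ vertices and $\sum_{uv\in E(H)}\max\{w_u,w_v\}\le dn'$ edges. At least half of its vertices have degree at most $4d$, so it has an acyclic set $A$ of size at least $kn'/(8d)$.

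For each $t\in[0,1)$, the vertices $(v,L)$ with $t\in L$ induce a copy of $H$. Restricting $A$ to this copy gives an acyclic set $A_t$ of $H$. Since $\int_0^1w(A_t)\,dt=|A|$, some $A_t$ is heavy enough. ∎

**Lemma 9.** Let $H\in\mathcal C$ have maximum degree at most $d_0$, where $\sqrt\Delta\le d_0\le\Delta$. Then $H$ has a random partial dicoloring with $O(d_0/k)$ colors in which each vertex is uncolored with probability at most $\varepsilon:=\Delta^{-1/10}$.

*Proof.* We describe one round, applied to an induced subdigraph of maximum degree at most $d\in[\Delta^{1/4},\Delta]$.

Sample each vertex independently with probability $d^{-3/4}$. Discard those with more than $2d^{1/4}$ sampled neighbors. By Markov's inequality, a sampled vertex is kept with probability at least $1/2$. Applying Lemma 8 to the kept vertices gives a random acyclic set $S$ with
$$\mathbb P(v\in S)\ge\frac k{64d},\qquad\mathbb P(u,v\in S)\le d^{-3/2}\quad(u\ne v).$$

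Use $t=\lceil128d/k\rceil$ independent copies of $S$ as new color classes. Each vertex is missed with probability at most $e^{-2}<1/4$. For distinct vertices, the events of being missed have covariance at most $td^{-3/2}=O(d^{-1/2})$. By Chebyshev's inequality, a given vertex has more than $d/2$ missed neighbors with probability $O(d^{-1/2})$. Leave the missed vertices of this kind permanently uncolored. The other missed vertices induce a subdigraph of maximum degree at most $d/2$.

Run rounds with $d=d_0,d_0/2,\dots$ until $d<\Delta^{1/4}$, and then finish greedily. This uses $O(d_0/k)$ colors. Each vertex is left uncolored with probability $O(\Delta^{-1/8})\le\varepsilon$. ∎

The next lemma shows that an uncolored set of minimum weight is sparse in every set with a small boundary. We write $\partial U$ for the set of edges with exactly one end in $U$.

**Lemma 10.** Suppose $H$ has a random partial $q$-dicoloring that misses each vertex with probability at most $\varepsilon$. Given weights $w_v\ge0$, let $F$ be a set of minimum weight with $\vec\chi(H-F)\le q$. Then for every $U\subseteq V(H)$,
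$$w(F\cap U)\le\varepsilon\,w(U)+\frac1q\sum_{uv\in\partial U}\min\{w_u,w_v\}.$$

*Proof.* Outside $U$, keep a fixed $q$-dicoloring of $H-F$. Inside $U$, use the random partial dicoloring with its colors permuted uniformly. Each edge of $\partial U$ is monochromatic with probability at most $1/q$. Uncolor a lighter end of each such edge. The result is a partial $q$-dicoloring whose expected uncolored weight is at most
$$w(F\setminus U)+\varepsilon w(U)+\frac1q\sum_{uv\in\partial U}\min\{w_u,w_v\}.$$
By minimality, this is at least $w(F)$. ∎

### 3.2 A partition into similar parts

Fix $D\in\mathcal C$ of maximum degree at most $\Delta$, with vertex set $V$. We may assume that it has no isolated vertex. Let $G$ be its underlying graph, and let $P$ be the adjacency matrix of $G$ divided by $\Delta$. For $R\subseteq V$, let $\Pi_R$ be the diagonal projection onto the coordinates in $R$. Matrix norms are operator norms, so $\|P\|\le1$. Put
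$$s=\lceil\Delta^{1/100}\rceil,\qquad h=\Delta/s.$$

**Lemma 11.** There is a partition of $V$ into $s$ parts such that every part $R$ satisfies:

(a) $|N(u)\cap R|\le2h$ for all $u\in V$;

(b) $\|P\Pi_RP-P^2/s\|=O(\Delta^{-1/10})$.

*Proof.* We adapt an argument of Bilu and Linial [4]. Assign the vertices to parts independently and uniformly. For a part $R$, put $\xi_v=\mathbf 1_{v\in R}-1/s$. For $S\subseteq V$, put
$$b_S(v)=\min\{|N(v)\cap S|/\sqrt\Delta,\ 2\}.$$

*Step 1: the local lemma.* Let $C$ be a nonempty set that is connected in the square of $G$. Let $\mathcal B_C$ be the event that
$$\Big|\sum_v\xi_v\,b_S(v)b_T(v)\Big|>\Delta^{0.3}|C|$$
for some part $R$ and some $S,T\subseteq C$, or that $C=\{u\}$ and (a) fails at $u$.

We have $\sum_v(b_S(v)b_T(v))^2\le8\sqrt\Delta\,|C|$. By Hoeffding's inequality, each choice of $R,S,T$ fails with probability at most $2\exp(-\Delta^{0.1}|C|/4)$. A union bound, together with Chernoff's bound for (a), gives $\mathbb P(\mathcal B_C)\le\Delta^{-6|C|}$.

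The event $\mathcal B_C$ is mutually independent of the events $\mathcal B_{C'}$ with $C'$ at distance more than $2$ from $C$. Each vertex lies in at most $(e\Delta^2)^t$ connected sets of size $t$. Put $y_C=\Delta^{-5|C|}$. The sum of $y_{C'}$ over the sets $C'$ within distance $2$ of $C$ is at most
$$2\Delta^2|C|\sum_{t\ge1}(e\Delta^{-3})^t\le|C|.$$
Since $\mathbb P(\mathcal B_C)\le y_Ce^{-2|C|}$, the asymmetric local lemma gives a partition avoiding every $\mathcal B_C$. This partition satisfies (a).

Fix a part $R$ and arbitrary sets $S,T\subseteq V$. Each neighborhood meets at most one component of $S\cup T$ in the square of $G$. Summing over the components gives
$$\Big|\sum_v\xi_v\,b_S(v)b_T(v)\Big|\le\Delta^{0.3}(|S|+|T|).\tag{5}$$

*Step 2: indicator vectors.* Write $E=P\Pi_RP-P^2/s$. Then
$$\mathbf 1_S^{\mathsf T}E\mathbf 1_T=\sum_v\xi_v(P\mathbf 1_S)_v(P\mathbf 1_T)_v,\qquad\sum_v(P\mathbf 1_S)_v(P\mathbf 1_T)_v\le\min\{|S|,|T|\}.$$
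Let $S'\subseteq S$ and $T'\subseteq T$ be independent random subsets, each keeping its elements independently with probability $\Delta^{-1/2}$. The binomial variable $Y=|N(v)\cap S'|$ has mean $\sqrt\Delta\,(P\mathbf 1_S)_v\le\sqrt\Delta$. Therefore $(Y-2\sqrt\Delta)_+\le(Y-\mathbb EY)^2/\sqrt\Delta$, and
$$\mathbb E\,b_{S'}(v)=(1-O(\Delta^{-1/2}))(P\mathbf 1_S)_v.$$
The same holds for $T'$. Apply (5) to $S',T'$ and take expectations. With $\eta=2\Delta^{-1/5}$, we obtain
$$|\mathbf 1_S^{\mathsf T}E\mathbf 1_T|\le\min\{\eta(|S|+|T|),\ |S|,\ |T|\}.\tag{6}$$

*Step 3: all vectors.* For nonnegative vectors $x,y$, put $S_a=\{v:x_v>a\}$ and $T_b=\{v:y_v>b\}$. Then
$$x^{\mathsf T}Ey=\int_0^\infty\!\!\int_0^\infty\mathbf 1_{S_a}^{\mathsf T}E\mathbf 1_{T_b}\,da\,db.$$
In (6), use the bound $|S_a|$ when $b<\sqrt\eta\,a$, the bound $|T_b|$ when $a<\sqrt\eta\,b$, and the first bound otherwise. Since $\int_0^\infty a|S_a|\,da=\|x\|^2/2$, and likewise for $y$, this gives
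$$|x^{\mathsf T}Ey|\le\sqrt\eta\,(\|x\|^2+\|y\|^2).$$
Splitting general vectors into positive and negative parts proves (b). ∎

For a part $R$, define the symmetric matrix $Q_R=s^2P\Pi_RP\Pi_RP$. With $E$ as above, $Q_R-P^3=s^2E\Pi_RP+sPE$. Hence
$$\|Q_R-P^3\|=O(s^{-8}),\qquad\|P\Pi_RP\|\le2/s.\tag{7}$$

### 3.3 Keeping the uncolored set sparse

By Lemmas 9 and 11(a), there is an integer $q$ with $h/k\le q=O(h/k)$ such that $D[R]$ satisfies the hypothesis of Lemma 10 for every part $R$. Put $\theta=s^{-1/2}$.

**Lemma 12.** Let $R$ be a part, and let $M$ be a symmetric matrix with $M\ge\theta Q_R$ entrywise. Then there is a set $F\subseteq R$ with $\vec\chi(D[R\setminus F])\le q$ and
$$\|M+P\Pi_FP\|\le\|M\|+O(k^2s^{-3/2}).$$

*Proof.* Combining the Perron vectors of the irreducible blocks of $M$ gives a positive vector $\psi$ with $M\psi\le\|M\|\psi$. Put $\bar\psi=P\psi$, which is also positive. Choose $F$ as in Lemma 10, for the digraph $D[R]$ and the weights $w_v=\bar\psi_v^2$.

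The matrix $M+P\Pi_FP$ is nonnegative, so it suffices to bound its quadratic form at a nonnegative unit vector $\phi$. Put
$$\bar\phi=P\phi,\qquad g_u=\phi_u/\psi_u,\qquad\bar g_v=\bar\phi_v/\bar\psi_v,\qquad\mathcal E=\sum_{vv'\in E(G[R])}\bar\psi_v\bar\psi_{v'}(\bar g_v-\bar g_{v'})^2.$$
Note that $\bar g_v$ is the average of $g$ over $N(v)$ with weights $\psi$. We have
$$\|M\|-\phi^{\mathsf T}M\phi\ \ge\ \frac12\sum_{u,u'}M_{uu'}\psi_u\psi_{u'}(g_u-g_{u'})^2\ \ge\ \frac{\theta s^2}{\Delta}\,\mathcal E\ =\ \frac{\sqrt s}{h}\,\mathcal E.\tag{8}$$
The first inequality follows by expanding the square and using $M\psi\le\|M\|\psi$. For the second, use $M\ge\theta Q_R$ and expand $Q_R$ as a sum over walks $u,v,v',u'$ with $v,v'\in R$. Then apply Jensen's inequality to the sums over $u\in N(v)$ and $u'\in N(v')$.

Next apply Lemma 10 to the sets $U=\{v\in R:\bar g_v^2>t\}$ and integrate over $t>0$. Since $\min\{w_v,w_{v'}\}\le\bar\psi_v\bar\psi_{v'}$, this gives
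$$\sum_{v\in F}\bar\phi_v^2\le\varepsilon\sum_{v\in R}\bar\phi_v^2+\frac1q\sum_{vv'\in E(G[R])}\bar\psi_v\bar\psi_{v'}\,|\bar g_v^2-\bar g_{v'}^2|.$$

Let $\zeta=2k/\sqrt s\le1$. For all $a,b\ge0$,
$$|a^2-b^2|\le(a-b)^2+2|a-b|\sqrt{ab}\le\frac2\zeta(a-b)^2+\zeta ab.$$
Also $\sum_{vv'\in E(G[R])}\bar\phi_v\bar\phi_{v'}\le h\sum_{v\in R}\bar\phi_v^2$, because $G[R]$ has maximum degree at most $2h$. Using $q\ge h/k$, we conclude that
$$\phi^{\mathsf T}P\Pi_FP\phi=\sum_{v\in F}\bar\phi_v^2\le(\varepsilon+\zeta k)\sum_{v\in R}\bar\phi_v^2+\frac{\sqrt s}{h}\,\mathcal E.\tag{9}$$

By (7), $\sum_{v\in R}\bar\phi_v^2\le2/s$. When (8) and (9) are combined, the terms in $\mathcal E$ cancel, leaving
$$\phi^{\mathsf T}(M+P\Pi_FP)\phi\le\|M\|+\frac2s\Big(\varepsilon+\frac{2k^2}{\sqrt s}\Big).$$
Since $\varepsilon\le s^{-1/2}$, the lemma follows. ∎

*Proof of Theorem 4.* Process the parts in turn, using $q$ new colors for each. Let $F^*$ be the set of vertices left uncolored in the parts processed so far, and consider the potential
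$$\Lambda=\|P\Pi_{F^*}P+\theta P^3\|.$$
Initially $\Lambda\le\theta$. To process a part $R$, apply Lemma 12 with $M=P\Pi_{F^*}P+\theta Q_R$, color $R\setminus F$, and add $F$ to $F^*$. By (7), this increases $\Lambda$ by at most $O(k^2s^{-3/2})$.

After all $s$ parts, entrywise domination gives
$$\|\Pi_{F^*}P\|^2=\|P\Pi_{F^*}P\|\le\Lambda=O(k^2s^{-1/2}).$$
So the adjacency matrix of $G[F^*]$ has norm $O(\Delta ks^{-1/4})$. This is at most $\Delta/k$ for large $\Delta$, because $k\le\log\Delta$. Every subgraph of $G[F^*]$ therefore has average degree at most $\Delta/k$, and $G[F^*]$ can be properly colored with at most $\Delta/k+1$ further colors. The total is at most $sq+\Delta/k+1=O(\Delta/k)$. ∎

This completes the proof of Theorem 1.

## 4. Digraphs without large bicliques

We now prove Theorem 3. Digons gain nothing from splitting labels, so we need a replacement for Lemma 5.

### 4.1 Covered edges

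Given $J\subseteq V$, call an edge *covered* if its ends have a common neighbor in $J$. For $0<\mu<1$, call $I\subseteq V$ *admissible* if every edge inside $I$ is covered and every vertex of $I$ has at most $1/(2\mu)$ neighbors in $J$. Put
$$\Gamma(I)=\sum_{z\in J}|N(z)\cap I|^2.$$

**Lemma 13.** Suppose $D$ has no biclique larger than $\omega$, and let $\gamma_0=20+4\log(\omega/\mu)$. Then for every $J$,
$$\mathrm{ac}(D)\ge\sum_{I\text{ admissible}}e^{-\mu\Gamma(I)-2\gamma_0e(I)}.$$

*Proof.* Consider the configurations whose set of labeled vertices is admissible. Call an edge *bad* if it is a digon or a backward arc. Let $B$ count the bad edges, and let $T$ count the tied arcs that are not in digons. For $0\le\nu\le\mu$, put
$$Z'(m,\nu,\gamma,\beta)=\sum_Xm^{-|X|}e^{-\nu\Gamma-\gamma T-\beta B}.$$
This is a pair model on the sites whose vertex has at most $1/(2\mu)$ neighbors in $J$. The term $\nu\Gamma$ gives each pair of vertices $u,v$ the factor $e^{-2\nu|N(u)\cap N(v)\cap J|}\ge e^{-1}$.

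Fix $z\in J$, and let $\Omega_z$ be the set of sites whose vertex lies in $N(z)$. Call two distinct sites of $\Omega_z$ *compatible* if they have the same label and their vertices do not form a digon. Every edge inside $N(z)$ is covered, so compatible sites have $\kappa\ge e^{-\gamma-1}$. A set of pairwise incompatible sites has size at most $m\omega$. The Motzkin–Straus theorem [15] therefore gives
$$\Big(\sum_{x\in\Omega_z}a_x\Big)^2\le m\omega\Big(\sum_{x\in\Omega_z}a_x^2+\sum_{(x,y)\text{ compatible}}a_xa_y\Big).$$
By (3), the right side has expectation at most $m\omega e^{\gamma+1}\mathbb E|X\cap\Omega_z|^2$. Also by (3), the expected number of bad edges inside $N(z)$ is at most $\frac12e^{-\beta}$ times the expectation of the left side. Every bad edge is covered, so summing over $z$ gives
$$\mathbb EB\le2m\omega e^{\gamma-\beta}\,\mathbb E\Gamma.$$

Differentiate as in Lemma 6(b), now decreasing $\nu$ as $\beta$ increases. This yields
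$$Z'(m,\nu-\delta,\gamma,\infty)\ge Z'(m,\nu,\gamma,\beta)\qquad\text{if }\delta:=2m\omega e^{\gamma-\beta}\le\nu.\tag{10}$$
Lemma 6(a) holds for $Z'$ with the same proof, since configurations with $B=0$ contain no digon.

The sum in the lemma is at most $Z'(1,\mu,\gamma_0,2\gamma_0)$. Apply (10) once, and then alternate Lemma 6(a) and (10) as in Proposition 7, with $\gamma_j=(6/5)^j\gamma_0$. The total decrease in $\nu$ is at most
$$2\omega e^{-\gamma_0}+\sum_{j\ge0}2^{j+2}\omega e^{-\gamma_j/4}\le(2e^{-20}+0.11)\mu<\mu,$$
so every step is valid. After $j$ splittings, the resulting quantity is at most $\mathrm{ac}(D)+2^ne^{-\gamma_j}$. Let $j\to\infty$. ∎

### 4.2 Many admissible sets

The next lemma uses a weighted random process in the style of Johansson [12]. Triangles normally obstruct such a process. Here, a triangle that creates a harmful correlation also creates a chance to cover one of its edges.

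**Lemma 14.** There is $c_0>0$ such that the following holds for large $d$. Let $G$ be an $n$-vertex graph of maximum degree at most $d$. Let $1\le k\le c_0\log d$, and put $W=kn/d$, $K=\log^2d$ and $\mu=K^{-4}$. Then there are random sets $I,J$, with $I$ admissible for $J$, such that
$$\operatorname{Ent}(I\mid J)\ge0.6\,W\log d,\qquad\mathbb E\,e(I)=O(kW),\qquad\mathbb E\,\Gamma(I)=O(W/\mu).$$

*Proof.* Initially $I=J=\emptyset$, and every vertex $u$ is *live* with weight $w_u=k/d$. Put $x_u=w_u$ if $u$ is live and $x_u=0$ otherwise. An addition of a vertex to $I$ or $J$ is a *selection*; a vertex may be selected more than once. Let $\sigma_u$ be the number of selections made so far in $N(u)$. The *load* of $u$ is $Y_u=x(N(u))+\sigma_u$.

Perform the following step $n$ times.

1. Choose a uniformly random vertex $v$. Let $L$ be the set of its live neighbors $u$ for which $uv$ is currently uncovered.
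2. With probability $x_v$, add $v$ to $I$. With probability $2x_v$, add it to $J$ instead. Otherwise make no selection.
3. If $v$ was added to $I$ in this step, set the weights in $L$ to zero. Otherwise divide them by $1-x_v$.
4. While some live $u$ has $w_u>d^{-0.9}$ or $Y_u>K$, declare it dead. Its weight is then fixed.

Each $w_u$ is a martingale. By item 3, every edge inside $I$ is covered.

*Edges.* Let $M=\sum_{uu'\in E(G)}x_ux_{u'}$, let $U$ be the same sum over the uncovered edges, and let $S=\sum_ux_u\sigma_u$. Let $\tau$ be the sum, over triangles $abc$, of $x_ax_bx_c$ times the number of uncovered edges of the triangle. Conditional on the current state, items 1–3 change $M$, $U$ and $S$ in expectation by at most
$$2\tau/n,\qquad-\tau/n,\qquad12M/n,$$
respectively. We check these bounds in turn.

- Given $v$, the mean of a term $x_ux_{u'}$ changes only if $u,u'\in L$, and then by a factor $1/(1-x_v)\le1+2x_v$. In a triangle, the number of corners lying on two uncovered edges is at most the number of uncovered edges.
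- Suppose $uu'$ is uncovered and $v$ is a common neighbor. According as $2$, $1$ or $0$ of its ends lie in $L$, its expected contribution to $U$ is multiplied by $(1-3x_v)/(1-x_v)^2$, by $(1-3x_v)/(1-x_v)$, or by $1-2x_v$. Each factor is at most $1-x_v$. For other $v$, its mean is unchanged.
- The vertex $v$ is selected with probability $3x_v$, and no weight more than doubles.

Put $\Phi=M+2U+S$. Initially $\Phi\le\frac32kW$. Killing a vertex $u$ reduces $\Phi$ by at least $x_uY_u$. Let $W'$ be the total weight killed because of large load. Then $\Phi+KW'$ increases in expectation by at most $12\Phi/n$ per step. At all times, therefore,
$$\mathbb E\Phi=O(kW),\qquad\mathbb EW'=O(kW/K).$$
The expected increase of $e(I)$ in a step is at most $S/n$. Hence $\mathbb Ee(I)=O(kW)$.

*Live weight.* The sum $\sum_uw_u\log(dw_u/k)$ increases in expectation by at most $4M/n$ per step, so its final mean is $O(kW)$. Its terms are nonnegative, because each weight is zero or at least $k/d$. Thus the expected total weight killed because $w_u>d^{-0.9}$ is $O(kW/\log d)$. If $c_0$ is small, the expected live weight is therefore between $0.99W$ and $W$ at all times.

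*Loads.* Fix a vertex $z$. In items 1–3, the increment of $Y_z$ has mean at most $3Y_z/n$. Its second moment is at most
$$\frac4n\sum_vx_v\,x(N(v)\cap N(z))^2+\frac6nY_z\le\frac{4K^2+6}{n}\,Y_z.$$
Here we used twice that every live vertex $u$ has $x(N(u))\le K$. Item 4 only reduces loads. So the mean of $(Y_z+K^2)^2$ grows by a factor at most $1+O(1/n)$ per step.

Just after $z$ is selected, $Y_z\le2K$. The expected number of selections is at most $3W$. Hence, at the end of the process,
$$\mathbb E\sum_{z\in I\cup J}Y_z^2=O(K^4W).$$
This gives the bound on $\mathbb E\Gamma(I)$. It also shows that, in expectation, only $O(W/K^2)$ vertices of $I$ have more than $K^3$ neighbors in $J$. Delete them from $I$, which is then admissible.

*Entropy.* After any selection of a vertex, its expected number of further selections is at most $3d^{-0.9}$. It follows that
$$\mathbb E|I|\ge0.98W,\qquad1.97W\le\mathbb E|J|\le2W.$$
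Conditional on the past, a step adds a specified vertex to a specified one of $I,J$ with probability at most $2d^{-0.9}/n$. A union bound over selection times gives
$$\mathbb P(I=A,\ J=B)\le(2d^{-0.9})^{|A|+|B|}.$$
So $\operatorname{Ent}(I,J)\ge2.95W\log(d^{0.9}/2)\ge2.62W\log d$. Subadditivity of entropy gives $\operatorname{Ent}(J)\le2W\log(en/(2W))\le2.01W\log d$. Subtracting proves the lemma. ∎

### 4.3 Proof of Theorem 3

We may assume that $\Delta$ is large, since $\vec\chi\le\Delta_{\min}+1$ by greedy coloring.

*Bounded maximum degree.* Let $H$ have $n$ vertices, maximum degree at most $d$ with $d$ large, and no biclique larger than $\omega$. Suppose $1\le k\le c\log d/\log(\omega\log d)$, where $c>0$ is a small constant. Take $I,J$ from Lemma 14. Apply Lemma 13 and (1) conditionally on $J$, and average over $J$. Since $\gamma_0=O(\log(\omega\log d))$,
$$\log\mathrm{ac}(H)\ge0.6W\log d-O(W)-O(\gamma_0kW)\ge0.5W\log d.$$
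By (2), $\vec\alpha(H)\ge W/3=kn/(3d)$.

Theorem 4 now shows that every digraph of maximum degree at most $\Delta$ with no biclique larger than $\omega$ satisfies
$$\vec\chi=O\big(\Delta\log(\omega\log\Delta)/\log\Delta\big).\tag{11}$$
When $\log\Delta/\log(\omega\log\Delta)$ is too small for Theorem 4 to apply, it is bounded by a constant, and (11) follows from the greedy bound.

*Bounded $\Delta_{\min}$.* Color the vertices with $d^+\le\Delta$ and the remaining vertices with separate palettes. Reversing arcs preserves $\vec\chi$, so it suffices to treat a digraph $D$ with $\Delta^+\le\Delta$. Put
$$y_v=\sum_{j\ge0}(2\Delta)^{-j}\cdot\#\{\text{directed walks of length }j\text{ ending at }v\}.$$
The series converges, because there are at most $|V|\Delta^j$ directed walks of length $j$. Moreover, $y_v\ge1$ and
$$\sum_{u\to v}y_u\le2\Delta\,y_v.\tag{12}$$

Call $\lfloor\log_2y_v\rfloor$ the *level* of $v$. Form $D'$ by keeping the arcs within levels, deleting the arcs that go to a higher level, and then replacing each arc that goes to a lower level by a digon.

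An acyclic set of $D'$ contains no descending arc of $D$. Any directed cycle of $D$ inside it would therefore lie in one level and be a cycle of $D'$. Hence $\vec\chi(D)\le\vec\chi(D')$.

By (12), each vertex has at most $4\Delta$ in-neighbors in $D$ at its own level or higher. So $D'$ has maximum degree at most $5\Delta$. Also by (12), vertices adjacent in $D'$ have levels differing by at most $\log_2\Delta+2$. Every biclique of $D'$ therefore has at most $\omega(\log_2\Delta+3)$ vertices. Applying (11) to $D'$ completes the proof. ∎
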